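\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ao}{\mathcal{A}^{\mathrm{ord}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\wh}{\widehat}
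\newcommand{\wt}{\widetilde}

\begin{document}

\title[Andr\'e--Oort in characteristic $p$]
{The Andr\'e--Oort conjecture for \\ ordinary abelian varieties in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and let $Z$ be a subvariety of the ordinary locus in the moduli space of $g$-dimensional principally polarized abelian varieties over $\overline{\mathbb{F}}_p$. If the special subvarieties of positive dimension are Zariski dense in $Z$, then $Z$ is an almost product with a special factor of positive dimension. This was conjectured by Jiang, and was known for $g\leq 5$ and inside products of GSpin Shimura varieties. We also show that the Zariski closure of any set of ordinary points linked by polarized isogenies involving only finitely many primes $\ell\neq p$ is a finite union of special subvarieties.
\end{abstract}

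\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{Special subvarieties in characteristic $p$}\label{s0.1}
A central problem in the geometry of Shimura varieties is to describe the Zariski closure of a set of special subvarieties. For Siegel moduli spaces over $\C$ the answer is the Andr\'e--Oort conjecture, proved by Tsimerman. Over $\overline{\mathbb{F}}_p$ every ordinary point is special, so one considers special subvarieties of positive dimension. Jiang conjectured that a subvariety of the ordinary locus in which these are dense splits off a special factor \cite[Conjecture 1.2]{J1}. He proved this inside products of GSpin Shimura varieties \cite{J1}. He then deduced it from a characteristic $p$ Mumford--Tate conjecture, and obtained it for $g\leq 5$ and under various hypotheses on monodromy \cite{J2}. In this paper we prove the conjecture for all $g$.

Our starting point is a method of Ardakov, Wei and Zhang \cite{AWZ} for studying ideals in Iwasawa algebras. The $p^r$-th powers of a group element induce the Frobenius twists of a single derivation. A determinant of Vandermonde type separates these twists into partial derivatives, and an ideal stable under the derivatives is controlled by a smaller Iwasawa algebra. By Serre--Tate theory the completed local rings of the ordinary locus are commutative Iwasawa algebras, and the method applies to the ideal of a subvariety. It turns an automorphism of a germ into a torus of translations. This torus will be the special factor.

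\subsection{Definitions}\label{s0.2}
As in \cite{J1}, $p$ is an odd prime. Put $k=\overline{\mathbb{F}}_p$, $W=W(k)$ and $K=W[1/p]$. We identify the completed algebraic closure of $K$ with $\C$ as an abstract field. Fix $N\geq 3$ prime to $p$. Let $\A$ be the moduli scheme over $W$ of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure, and let $\Ao\subseteq\A_k$ be the ordinary locus. Subvarieties are closed and irreducible. We write $Z^{/z}$ for the completion of $Z$ at a closed point $z$, and call its irreducible components \emph{branches}.

Let $o\in\A(\C)$, let $V=H_1(A_o,\Q)$ and let $h$ be the homomorphism defining its Hodge structure. If $h$ factors through a reductive $\Q$-subgroup $G\subseteq\GSp(V)$, then the image $S\subseteq\A_\C$ of $G(\mathbb{R})^+h$ is a \emph{special subvariety}. Its \emph{reduction} $\overline S\subseteq\Ao$ is the ordinary part of the special fibre of its integral Zariski closure. A subvariety of $\Ao$ is \emph{special} if it is a component of some $\overline S$.

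We now spell out the almost products which occur in Jiang's conjecture. Let $o$ be a CM point, and let $G_1,G_2\subseteq\Sp(V)$ be commuting semisimple $\Q$-groups normalized by $h$. The triples
\[(g_1h,\ g_2h,\ g_1g_2h),\qquad g_i\in G_i(\mathbb{R})^+,\]
sweep out a special subvariety $P\subseteq\A_\C^3$. If $S_1,S_2,S$ are its three projections, then $P$ is a finite correspondence between $S_1\times S_2$ and $S$. We call $Z\subseteq\Ao$ \emph{quasi-weakly special} if, for some such data with $\dim S_1>0$, there are a component $Z_1$ of $\overline S_1$ and subvarieties $Z_2\subseteq\overline S_2$ and $Z^\sharp\subseteq\overline P$ such that the projections induce dominant quasi-finite maps
\[Z_1\times Z_2\longleftarrow Z^\sharp\longrightarrow Z.\]

\subsection{Main results}\label{s0.3}
Jiang's conjecture is the implication (a)$\Rightarrow$(b) of the following theorem.

\begin{thmA}
For a subvariety $Z\subseteq\Ao$ the following are equivalent.
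\begin{enumerate}[{(}a{)}]
\item The union of the positive-dimensional special subvarieties contained in $Z$ is Zariski dense in $Z$.
\item $Z$ is quasi-weakly special.
\item At some smooth point $z\in Z$, some automorphism of the Serre--Tate torus restricts to an automorphism of $Z^{/z}$ of infinite order.
\end{enumerate}
\end{thmA}

There is also a statement of Andr\'e--Oort type for points. Let $\cL$ be a set of primes different from $p$. The \emph{$\cL$-Hecke orbit} of $x\in\A(k)$ consists of those $y$ for which there is an isogeny $A_x\to A_y$ which respects the polarizations up to a scalar and whose degree is a product of primes in $\cL$.

\begin{thmB}
Let $\cL$ be finite and let $\Xi$ be any subset of the $\cL$-Hecke orbit of a point of $\Ao(k)$. Then every irreducible component of the Zariski closure of $\Xi$ in $\Ao$ is special.
\end{thmB}

Chai proved that the whole orbit is dense when $\cL$ is non-empty \cite{C1}. Theorem B is a characteristic $p$ form of the Andr\'e--Pink conjecture, analogous to a theorem of Boxall on semi-abelian varieties \cite{B}. Lam and Shankar \cite{LS} have treated Hecke orbits of points over function fields with big monodromy, a hypothesis which excludes $k$-points.

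Both proofs pass through \emph{linear} subvarieties, whose branches are subtori of Serre--Tate tori. We need the crystalline monodromy of such a variety to be rational in the Betti homology of its canonical lifts, and we prove this in Theorem \ref{s3.8}. That step includes the assertion that linear subvarieties are special, conjectured in \cite{C2} and proved in \cite{J2} for proper varieties with unramified monodromy; see \cite{JS} for related algebraicity results. The variety $Z$ in Theorem A need not be linear, and we do not prove the Mumford--Tate conjecture for it. The method of \cite{AWZ}, in the form of Theorem \ref{s1.4}, takes the place of that conjecture.

\subsection{An outline of the paper}
Section 1 deals with twisted derivations and invariant prime ideals. Section 2 collects what we need about Serre--Tate coordinates, Hecke towers and monodromy. Linear subvarieties are studied in Section 3; a reader willing to accept Theorem \ref{s3.8} can omit \S\S\ref{s3.3}--\ref{s3.7}. Theorems A and B are proved in Section 4, and Section 5 comments on their hypotheses.

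\section{Preparatory results}

\subsection{The Moore determinant}\label{s1.1}
Let $v$ be a discrete valuation on a field of characteristic $p$.

\begin{lem}
Let $w_1,\ldots,w_m$ be elements of the valuation ring whose residues are linearly independent over $\Fp$. If $c_1,\ldots,c_m$ are elements of the field such that $v(\sum_i w_i^{p^r}c_i)\to\infty$ as $r\to\infty$, then all $c_i$ are zero.
\end{lem}

\begin{proof}
The determinant of $(w_i^{p^j})_{0\leq j<m,\,1\leq i\leq m}$ is a product of non-trivial $\Fp$-linear combinations of the $w_i$ \cite[Lemma 1.1]{AWZ}, so it is a unit. Hence $(w_i^{p^{r+j}})$ is invertible over the valuation ring for every $r$. Therefore each $v(c_i)$ is at least $\min_{0\leq j<m}v(\sum_a w_a^{p^{r+j}}c_a)$, which tends to infinity.
\end{proof}

\subsection{Formal tori}\label{s1.2}
Let $\Lambda$ be a free $\Zp$-module of finite rank and let $\Omega=k[[\Lambda^\vee]]$ be the Iwasawa algebra of its dual. Write $t^\chi\in\Omega$ for the group element $\chi\in\Lambda^\vee$. Then $\Spf\Omega$ is the formal torus $\wh\Lambda:=\Lambda\otimes\wh{\mathbb{G}}_m$, and its subtori correspond to the saturated submodules of $\Lambda$. An ideal is \emph{controlled} by a closed subgroup $X\subseteq\Lambda^\vee$ if it is generated by its intersection with $k[[X]]$.

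Each $\nu\in\Lambda/p^n\Lambda$ defines a $\mathbb{Z}/p^n$-grading of $\Omega$ in which $t^\chi$ has degree $\langle\chi,\nu\rangle$. An ideal is homogeneous for this grading exactly when it is stable under translation by $\nu(\mu_{p^n})$.

Let $\cZ\subseteq\wh\Lambda$ be a \emph{formal subvariety}, that is, the zero locus of a prime ideal $\fp$. Its \emph{span} $\Lambda(\cZ)$ is the lattice of the smallest subtorus containing it, namely the annihilator of $\{\chi:t^\chi-1\in\fp\}$. Its \emph{stabilizer} is
\[\Sigma(\cZ):=\{\nu\in\Lambda:\ \fp\text{ is homogeneous for }\nu\bmod p^n\text{ for all }n\}.\]
Thus $\nu\in\Sigma(\cZ)$ if and only if translation by $\nu(\wh{\mathbb{G}}_m)$ preserves $\cZ$. It follows that $\Sigma(\cZ)$ is a saturated submodule of $\Lambda(\cZ)$. Moreover $\cZ$ is the inverse image of a formal subvariety, with full span and zero stabilizer, of the torus with lattice $\Lambda(\cZ)/\Sigma(\cZ)$. In particular $\cZ$ is a subtorus if and only if $\Sigma(\cZ)=\Lambda(\cZ)$.

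\subsection{Twisted derivations}\label{s1.3}
Here is the argument of \cite[\S\S1.4, 3.3]{AWZ} in our setting. The idea of running it with a valuation on $\Omega/\fp$ comes from \cite{A}.

\begin{prop}
Suppose that $\Lambda(\cZ)=\Lambda$ and that $\fp$ is stable under an element $u\in\GL(\Lambda^\vee)$ of infinite order. Then $\fp$ is controlled by a subgroup of index $p$.
\end{prop}

\begin{proof}
After passing to a power we have $u\equiv1\bmod p^2$. Put $\varphi=\log u\neq0$. Choose a discrete valuation $v$ of the fraction field of $\Omega/\fp$, with values in $\mathbb{Z}$, which dominates the local ring $\Omega/\fp$. Put $y(\chi)=t^{\varphi\chi}-1$ and $\lambda=\min_\chi v(y(\chi))$. Then $1\leq\lambda<\infty$, because $\cZ$ has full span.

The class of $y(\chi)$ modulo elements of valuation greater than $\lambda$ is an additive function of $\chi$. So there are a basis $\chi_1,\ldots,\chi_d$ of $\Lambda^\vee$ and an integer $m\geq1$ such that the classes of $y_i:=y(\chi_i)$ are $\Fp$-independent for $i\leq m$ and zero for $i>m$. Put $t_i=t^{\chi_i}$ and $\partial_i=t_i\,\partial/\partial t_i$.

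Let $r\geq1$. Since $u^{p^r}\chi_i-\chi_i\in p^r\varphi\chi_i+p^{2r}\varphi\Lambda^\vee$, we can write $u^{p^r}t_i=t_i(1+\epsilon_i)$ with $v(\epsilon_i-y_i^{p^r})\geq p^{2r}\lambda$. Taylor's formula gives
\[u^{p^r}f-f\equiv\sum_{i=1}^d\epsilon_i\,\partial_if \mod (\epsilon_1,\ldots,\epsilon_d)^2 .\]
If $f\in\fp$ then the left side lies in $\fp$, and therefore
\[v\Big(\sum_{i\leq m}y_i^{p^r}\partial_if\Big)\geq p^r(\lambda+1).\]
Divide by $y_1^{p^r}$ and apply Lemma \ref{s1.1} with $w_i=y_i/y_1$. We obtain $\partial_1\fp\subseteq\fp$.

The eigenspaces of $\partial_1$ form a $\mathbb{Z}/p$-grading of $\Omega$, so $\fp$ is homogeneous. Since $t_1$ is a unit of degree one, $\fp$ is generated in degree zero. It is therefore controlled by $\langle p\chi_1,\chi_2,\ldots,\chi_d\rangle$.
\end{proof}

\subsection{Rigidity}\label{s1.4}
When no eigenvalue of $u$ is a root of unity, the next result is Chai's rigidity theorem for tori \cite{C3}. We shall also need automorphisms with fixed vectors. The statement is a commutative case of the control theory of \cite{A}, and we claim no novelty for it.

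\begin{thm}
If $u\in\GL(\Lambda)$ preserves a formal subvariety $\cZ$, then $u$ has finite order on $\Lambda(\cZ)/\Sigma(\cZ)$.
\end{thm}

\begin{proof}
By \S\ref{s1.2} we may assume that $\Lambda(\cZ)=\Lambda$ and $\Sigma(\cZ)=0$. Suppose that $u$ has infinite order. By Proposition \ref{s1.3}, $\fp$ is controlled by a subgroup $X_1$ of index $p$. The prime $\fp\cap k[[X_1]]$ again has full span and is stable under a power of $u$, so we can repeat the argument. Thus $\fp$ is controlled by open subgroups $X$ of arbitrarily large index.

The groups $\Lambda^\vee/X$ have unbounded exponent. Hence for each $n$ there is $\nu_n\in\Lambda\setminus p\Lambda$ such that $\fp$ is homogeneous for $\nu_n\bmod p^n$. A limit point of the $\nu_n$ is a non-zero element of $\Sigma(\cZ)$, a contradiction.
\end{proof}

\section{Serre--Tate tori and monodromy}

\subsection{Canonical coordinates}\label{s2.1}
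For $x\in\A(k)$ let $D_x$ be the covariant Dieudonn\'e isocrystal of $A_x$, and put $\End^0=\End\otimes\,\Q$. The \emph{Frobenius torus} $T_x$ is the $\Q$-Zariski closure of the group generated by a sufficiently divisible power $\pi$ of a Frobenius endomorphism of $A_x$. It is central in $\End^0(A_x)^\times$, and it contains the scalars and the slope cocharacter.

For every lift $B$ of $A_x$ to a finite extension of $W$ we have identifications
\[D_x\otimes_K\C=H_1^{\mathrm{dR}}(B_\C)=H_1(B_\C,\Q)\otimes\C .\]
An element of $\End^0(A_x)$ lifts to $B$ if and only if it preserves the Hodge filtration \cite{BO}. For a complex abelian variety, we call a subspace of $\End(H_1^{\mathrm{dR}})$ \emph{rational} if it is spanned by endomorphisms of the rational Betti homology.

Let $x$ be ordinary. We recall the following from \cite{Ka}. The deformation space $\A^{/x}$ is a formal torus over $W$, whose cocharacter lattice we denote by $\Lambda_x$. Its identity is the canonical lift. Let $V_x$ be the rational homology of this lift and $F_x$ its Hodge filtration. The Hodge decomposition of $V_x\otimes\C$ is the slope decomposition. It grades $\End(V_x)\otimes\C$ in degrees $-1,0,1$, and
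\[\mathfrak{sp}(V_x\otimes\C)^{-1}=\Lambda_x\otimes\C .\]
The Gauss--Manin connection carries the Hodge filtration of the deformation with parameter $t$ to $\exp(\log t)F_x$, where $\log t\in\Lambda_x\otimes\C$. The Galois Frobenius acts on $\Lambda_x$ as a scalar multiple of $\pi^{\pm1}$. So a subspace of $\Lambda_x\otimes\Qp$ which is stable under an open subgroup of the Galois group is $T_x$-stable.

We shall use \emph{Noot's theorem} \cite[Theorem 3.7]{N}. At an ordinary point, the completion of the integral closure of a special subvariety $S$ in $\A$ is, after a finite extension of $W$, a finite union of torsion translates of subtori. In particular the branches of $\overline S$ are subtori.

\begin{lem}
Let $x$ be ordinary, let $G\subseteq\GSp(V_x)$ be a reductive $\Q$-group containing $T_x$, and let $S$ be the associated special subvariety through the canonical lift. If $\Lambda'\subseteq\Lambda_x$ is saturated and lies in $\Lie G_\C$, then $\wh{\Lambda'}\subseteq\overline S$.
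\end{lem}

\begin{proof}
The period map identifies the formal neighbourhood of the canonical lift in $\A_\C$ with that of $F_x$ in the Lagrangian Grassmannian. It takes a branch of $S$ to the germ of $G_\C F_x$. Hence the equations of $S$, restricted to the torus $\Lambda'\otimes\wh{\mathbb{G}}_m$ in characteristic zero, have zero Taylor expansion at the identity. They therefore vanish on this torus, and so do their reductions.
\end{proof}

\subsection{Gradings on Igusa covers}\label{s2.2}
Let $\mathrm{Ig}_n\to\Ao$ be the finite \'etale cover trivializing the \'etale quotient of $A[p^n]$. On $\mathrm{Ig}_\infty=\varprojlim\mathrm{Ig}_n$ all the $\Lambda_x$ are identified with one lattice $\Lambda$. By Kummer theory, the extension class of $A[p^n]$ is given Zariski locally on $\mathrm{Ig}_n$ by units $t_n^\chi$, for $\chi\in\Lambda^\vee$. At every point these agree with the Serre--Tate coordinates $t^\chi$ up to $p^n$-th powers \cite[\S2]{C2}. Consequently
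\[\cO_{\mathrm{Ig}_n}=\bigoplus_{\chi\in\Lambda^\vee/p^n}\cO_{\mathrm{Ig}_n}^{\,p^n}\,t_n^\chi .\]
This is a global version of the Frobenius pairs of \cite[\S2.1]{AWZ}. It shows that the gradings of \S\ref{s1.2} on all the completed local rings come from gradings of the structure sheaf.

Part (a) below is due to Chai \cite{C2}, and (c) is a variant of Jiang's geometric squeeze theorem \cite{J1}.

\begin{lem}
Let $Z\subseteq\Ao$ be a subvariety.
\begin{enumerate}[{(}a{)}]
\item The rank of $\Lambda(\cZ)$ is the same for all branches $\cZ$ of $Z$.
\item The rank $s(Z)$ of $\Sigma(Z^{/z})$ is the same for all smooth points $z$.
\item The points $z$ such that $Z^{/z}$ contains a subtorus of dimension $s(Z)+1$ are not Zariski dense in $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an irreducible component $Z_\infty$ of the preimage of $Z$ in $\mathrm{Ig}_\infty$, with images $Z_n\subseteq\mathrm{Ig}_n$. Every branch of $Z$ lifts to $Z_\infty$.

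(a) We have $t^\chi=1$ on a branch if and only if $t^\chi$ is a $p^n$-th power in its fraction field for all $n$. That field is separable over $k(Z_n)$. So the condition says that $t_n^\chi$ is a $p^n$-th power in $k(Z_n)$ for all $n$, which does not involve the branch.

(b) Since $Z_n$ is irreducible, $\nu$ lies in the stabilizer at a smooth point if and only if the ideal sheaf of $Z_n$ is homogeneous for $\nu\bmod p^n$, for all $n$.

(c) Suppose otherwise. Lift a dense set of such smooth points to $Z_\infty$, and let $\Lambda(z)\subseteq\Lambda$ be the lattices of the subtori. There are finitely many summands of $\Lambda/p^n\Lambda$. By compactness there is thus a summand $\Lambda_\infty$ of rank $s(Z)+1$ such that, for every $n$, the points $z$ with $\Lambda(z)\equiv\Lambda_\infty\bmod p^n$ are dense.

Let $\nu\in\Lambda_\infty$, and let $f=\sum_a f_a$ be the decomposition for $\nu\bmod p^n$ of a local equation of $Z_n$. At each of these points the restriction of $f$ to $\nu(\mu_{p^n})$ is zero. This restriction is $\sum_af_a(z)t^a$, so $f_a(z)=0$ for all $a$. By density every $f_a$ vanishes on $Z_n$. Hence $\Lambda_\infty$ lies in the stabilizer, a contradiction.
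\end{proof}

We call $Z$ \emph{linear} if one of its branches is a subtorus. By (a) they then all are, so the normalization of $Z$ is smooth.

\subsection{Hecke towers}\label{s2.3}
For a set $\cL$ of primes different from $p$, let $\A_\cL$ be the inverse limit of the moduli spaces over $k$ of levels $Nm$, where $m$ is a product of primes in $\cL$. It is a pro-\'etale Galois cover of $\A_k$, and the adelic group $\Sp_{2g}(\mathbb{A}_\cL)$ acts on it.

A \emph{sheet} over $Z\subseteq\Ao$ is an irreducible component $\wt Z$ of the preimage in $\A_\cL$ of the closure of $Z$ in $\A_k$. The stabilizer $\Gamma$ of $\wt Z$ in the covering group is the geometric monodromy group. Through a point above a smooth point of $Z$ there passes exactly one sheet.

Call a polarized self-quasi-isogeny $\delta$ of $A_x$ \emph{$\cL$-integral} if, at every prime outside $\cL$ including $p$, it is an automorphism respecting the level structure. A point $\tilde x$ above $x$ embeds the group of such $\delta$ in $\Sp_{2g}(\mathbb{A}_\cL)$, as the stabilizer of $\tilde x$. If $x$ is ordinary, then $\delta$ acts on the completion at $\tilde x$ through its action on $\Lambda_x$.

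Let $T$ be a $\Q$-subgroup of the unitary group of $\End^0(A_x)$. Then $T(\mathbb{R})$ is compact, so the $\cL$-integral elements of $T(\Q)$ are cocompact in $T(\mathbb{A}_\cL)$.

For a semisimple group $H$ over $\Ql$, let $H^+\subseteq H(\Ql)$ be the subgroup generated by the unipotent elements. If $H$ has no anisotropic factor, then $H^+$ is open of finite index, and its cocompact discrete subgroups are Zariski dense \cite[I.2.3, II.4]{M}. If $H$ is also almost simple, then every unbounded open subgroup contains $H^+$, by a theorem of Tits \cite{Pr}.

\subsection{Monodromy groups}\label{s2.4}
Let $X$ be a smooth connected variety with a morphism to $\A_k$, and choose a model over a finite field. Let $G_\ell(X)$ be the identity component of the arithmetic $\ell$-adic monodromy group, and $H_\ell(X)$ its derived group. Let $G_p(X)_x\subseteq\GSp(D_x)$ be the identity component of the monodromy group of the overconvergent $F$-isocrystal $D$ of the family. Its Lie algebra is the fibre $\fg(X)_x$ of a sub-isocrystal $\fg(X)\subseteq\End D$. Put $\fh(X)=[\fg(X),\fg(X)]$. We use the following known facts.

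\begin{enumerate}
\item[(M1)] These groups are reductive, and each is the product of its derived group and $T_x$. The image of the geometric fundamental group is commensurable with a compact open subgroup of $H_\ell(\Ql)$. See \cite{D1,Pa}.
\item[(M2)] The groups $G_\ell$ and $G_p$, with their tautological representations, become isomorphic over a common algebraically closed field \cite[Theorem 1.2.1]{D1}. By Zarhin's theorem, it follows that the commutant of each is spanned by the algebra $E\subseteq\End^0(A_x)$ of endomorphisms of the geometric generic fibre.
\item[(M3)] The torus $T_x$ is maximal in $G_\ell$ whenever the Frobenius element lies in a certain dense open subset of $G_\ell$ (Serre; see \cite{Ch,D1}). By Chebotarev's theorem such points are Zariski dense in $X$. If $G_\ell$ is split, then so are those at which $T_x$ is maximal and split over $\Ql$.
\item[(M4)] If $x$ is ordinary, then $\fg(X)_x^{-1}$ is spanned by the lattice of the smallest subtorus containing the image of $X^{/x}$. This combines Chai's local monodromy theorem \cite[\S\S3--4]{C2} with D'Addezio's parabolicity theorem \cite{D2}; see also \cite{DvH,J1}.
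\end{enumerate}

Two consequences of (M2) will be useful. First, pulling back along $X'\to X$ can only shrink $\fg(X)$, and it leaves $\fg(X)$ unchanged if the map is dominant, since this is true of $\dim G_\ell$. For a subvariety $Z$ we therefore define these objects using the smooth locus of its normalization.

Second, the identity component of the intersection of $T_x$ with the derived group is a $\Q$-torus, which is the same for $G_\ell$ and $G_p$. Indeed, up to finite index it is cut out by the determinants on the images of the central idempotents of $E\otimes\overline\Q$.

\section{Linear subvarieties}

\subsection{A criterion for linearity}\label{s3.1}
Let $T_x^1$ be the identity component of the subgroup of $T_x$ preserving the polarization.

\begin{lem}
Let $\cL$ consist of all primes other than $p$. Let $\wt Z$ be a sheet over $Z$ and let $\tilde x\in\wt Z$ lie above $x\in Z$. If $\wt Z$ is stable under the $\cL$-integral elements of $T_x^1(\Q)$, then $Z$ is linear. In particular, the Zariski closure of a $T_x$-stable subtorus of $\wh{\Lambda_x}$ is linear.
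\end{lem}

\begin{proof}
The weights of $T_x$ on $\Lambda_x$ are trivial on the scalars and non-trivial on the slope cocharacter, so they are non-trivial on $T^1_x$. The closure of $T_x^1(\Q)$ in $T^1_x(\Qp)$ is open. We can therefore find an $\cL$-integral $\delta$ none of whose eigenvalues on $\Lambda_x$ is a root of unity. A power of $\delta$ preserves a branch $\cZ$ of $\wt Z$ at $\tilde x$, and Theorem \ref{s1.4} gives $\Lambda(\cZ)=\Sigma(\cZ)$. For the last assertion, take $\wt Z$ to be the Zariski closure of the subtorus in $\A_\cL$.
\end{proof}

\subsection{Hecke symmetry}\label{s3.2}
For the rest of this section $Z$ is linear.

\begin{prop}
Let $x$ be a point of the normalization of $Z$ such that $T_x$ is maximal, and let $\ell\nmid pN$ be a prime at which $T_x$ splits. Then each sheet $\wt Z\subseteq\A_{\{\ell\}}$ is stable under $H_\ell(Z)^+$.
\end{prop}

\begin{proof}
The sheet is the Zariski closure of a lift of the branch at $x$, which is a $T_x$-stable subtorus. So it is stable under the $\{\ell\}$-integral elements of $T_x^1(\Q)$. These are cocompact in $T_x^1(\Ql)$, so for each root $\alpha$ one of them satisfies $|\alpha(\delta)|_\ell\neq1$. By (M1), $\Gamma$ contains an open subgroup of the root group of $\alpha$. Its conjugates by the powers of $\delta$ exhaust the root group, and the root groups generate $H_\ell(Z)^+$.
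\end{proof}

\subsection{A finite orbit}\label{s3.3}
By (M3) we may fix $\ell$ as in Proposition \ref{s3.2}. Write $H=H_\ell(Z)$, which is split. Let $Z'$ be the normalization of the closure of $Z$ in $\A_k$, and let $\wt Z'$ be the normalization of a sheet. Then $\wt Z'$ is a $\Gamma$-torsor over $Z'$, and $H^+$ acts on it.

The quotient $\wt Z'/(\Gamma\cap H^+)$ is of finite type. Hence there is a minimal non-empty closed $H^+$-stable subset $\wt Y\subseteq\wt Z'$. Let $Y\subseteq\A_k$ be its image, which is closed. The use of stratifications below follows the work of Chai and Oort on Hecke orbits.

\begin{prop}
The set $Y$ is finite.
\end{prop}

\begin{proof}
The Ekedahl--Oort strata, defined by the isomorphism type of $A[p]$, are Hecke stable. A stratum of least dimension which meets $Y$ meets it in a closed set. By minimality, $Y$ lies in that stratum.

The stratification extends to the minimal compactification, where a boundary point with abelian part $B_0$ has the type of the product of $B_0$ with an ordinary abelian variety. The extended strata are quasi-affine \cite[\S6]{O}, \cite{GK}.

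Suppose that $Y$ contains a curve. Its closure must leave the stratum, and it can do so only at the boundary. We obtain a point $\xi\in Y(k((\tau)))$ with semistable reduction of toric rank $r>0$, such that the abelian part $B/k[[\tau]]$ of its Raynaud extension has different types on its two fibres. Let $v$ be the $\tau$-adic valuation on an algebraic closure of $k((\tau))$, and let $b$ be the monodromy pairing on the period lattice of $\xi$.

Lift $\xi$ to $\wt Y$. Inertia acts through $\Gamma$, so its logarithm is an element $e\in\Lie H$ with $e^2=0$. The Jacobson--Morozov theorem gives an element of $H^+$ which acts by $\ell$, $1$ and $\ell^{-1}$ on $\operatorname{im}e$, $\ker e/\operatorname{im}e$ and $V_\ell/\ker e$ respectively. These three spaces correspond to the torus, the abelian part and the period lattice. Applying the powers of this element to the Tate module of $\xi$, we obtain points $\xi_j$ of $Y$ over finite extensions of $k((\tau))$. They have the same abelian part $B$, and their monodromy pairings with respect to $v$ are isomorphic to $\ell^{-2j}b$.

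Now fix a smooth toroidal compactification \cite[Chapters III--IV]{FC}. Its completions along the strata of toric rank $r$ are covered by finitely many noetherian affine charts $\Spf R_i$, on which the boundary has an equation $f_i$. Over $R_i$ there is a degenerating family with an abelian part $B_i$. Every $\xi_j$ comes from an integral point of some $\Spec R_i$. The valuation of $f_i$ at such a point is a function of the monodromy pairing which is homogeneous of degree one. So it tends to zero along the $\xi_j$.

Let $\mathfrak a_i\subseteq R_i$ define the closure of the preimage of $Y$ in $\Spec R_i[1/f_i]$. Let $\mathfrak b_i$ be the pullback, by $B_i$, of the ideal of the closure of the stratum of $B\bmod\tau$. That closure does not meet the stratum of the generic fibre of $B$. Where $f_i\neq0$, the $p$-torsion of the family has the same local-local part as $B_i[p]$, so the two types determine each other. Thus $\mathfrak a_i+\mathfrak b_i$ has no zero with $f_i\neq0$, and $f_i^m\in\mathfrak a_i+\mathfrak b_i$ for some $m$ independent of $i$. Evaluating at $\xi_j$ gives
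\[m\,v(f_i(\xi_j))\geq v(\mathfrak b_i(\xi_j)).\]
The right side is positive and depends only on $B$. This is a contradiction.
\end{proof}

\subsection{Monodromy spanned by endomorphisms}\label{s3.4}
The first step in the next proof is Tate's finiteness argument, in the group-theoretic form used by Kisin and in \cite{KMS}.

\begin{prop}
Let $X\to Z'$ be an alteration with $X$ smooth. There are a point $y\in X(k)$ and a connected reductive $\Q$-group $M\subseteq\End^0(A_y)^\times$, containing $T_y$, such that $\fg(X)_y=\Lie M\otimes K$.
\end{prop}

\begin{proof}
Take $\tilde y\in\wt Y$, with image $y_0\in Z'$, and let $\Delta$ be its stabilizer in $H^+$. It is discrete, and consists of self-quasi-isogenies of $A_{y_0}$. By Proposition \ref{s3.3}, the compact group $\Gamma\cap H^+$ has finitely many orbits on $\wt Y$. So $\Delta$ is cocompact, and hence Zariski dense in $H$. Its Zariski closure $I$ in $\End^0(A_{y_0})^\times$ is therefore a $\Q$-form of $H$.

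Consider all the subalgebras $\fg(X')_{y'}\subseteq\End D_{y_0}$, where $X'$ is smooth and connected, $X'\to Z'$ is dominant, and $y'$ lies above $y_0$. We claim that there are only finitely many. After altering $X'$ we may assume that it maps to $X$. By \S\ref{s2.4} it then suffices to consider the points of the fibre of $X$ over $y_0$. On a smooth connected curve mapping to this fibre $D$ is constant, and hence so is the sub-isocrystal $\fg(X)$. Thus the subalgebra is constant on each connected component of the fibre, which proves the claim.

Each $\delta\in\Delta$ gives a pointed finite \'etale self-correspondence of $(Z',y_0)$, together with a quasi-isogeny between the two families on it which specializes to $\delta$. So $\Delta$ permutes our finite set of subalgebras. Since $I$ is connected, it normalizes each of them.

Choose $y\in X$ above $y_0$ and put $\fh=\fh(X)_y$. As $\fh$ is semisimple, any $a\in\Lie I\otimes K$ is uniquely a sum $a_1+a_2$, with $a_1\in\fh$ and $a_2$ centralizing $\fh$. The map $a\mapsto a_2$ is a homomorphism of Lie algebras. The torus $T_y$ commutes with $a$, hence with $a_2$. By (M1) and (M2) it follows that $a_2\in E\otimes K$.

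Both $I$ and $\fh$ commute with $E$, so $a_2$ is central in $E\otimes K$. Since $\Lie I$ is perfect, $a_2=0$. Thus $\Lie I\otimes K\subseteq\fh$, and the dimensions agree by (M2). Take $M=IT_y$.
\end{proof}

\subsection{Propagation of rationality}\label{s3.5}
Let $\fg$ be the Lie algebra of a connected reductive group $G$ of symplectic similitudes which contains the scalars. Call a Lagrangian subspace \emph{adapted} to $\fg$ if it is a weight space of a cocharacter of $G$ with weights $0$ and $1$. The adapted subspaces form finitely many $G$-orbits, all of them projective. Loci on which the Hodge filtration is adapted are versions of the crystalline Hodge loci of \cite{J2}.

\begin{lem}
Let $\mathcal X$ be a smooth rigid analytic space over the $p$-adic field $\C$ with a morphism to $\A_\C^{\mathrm{an}}$. Let $\fg\subseteq\End H_1^{\mathrm{dR}}$ be a horizontal subbundle of such Lie algebras. Let $\mathcal Y\subseteq\mathcal X$ be an irreducible closed analytic subset along which the Hodge filtration is adapted to $\fg$. If $\fg$ is rational at one point of $\mathcal Y$, then it is rational at every point of $\mathcal Y$.
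\end{lem}

\begin{proof}
Suppose that $\fg$ is rational at $\xi$, with $\Q$-group $G$ and Hodge filtration $F$. The rational tensors fixed by $G$ have weight zero and lie in $\mathrm{Fil}^0$, so they are Hodge classes. Hence $G$ contains the Mumford--Tate group. It defines a connected Shimura variety $S'$, with a finite unramified map to $\A_\C$ and a base point above the image of $\xi$. The algebra $\Lie G$ gives an algebraic horizontal subbundle $\fg'$ on $S'$, all of whose fibres are rational.

Near $\xi$ the bundle $\fg$ is constant, so the period map takes $\mathcal Y$ into $G_\C F$. Therefore the formal neighbourhood of $\xi$ in $\mathcal Y$ lifts to $S'$, and $\fg=\fg'$ on it. Let $\mathcal Y'$ be the closed subspace of $\mathcal Y\times_{\A}S'$ where $\fg=\fg'$. It is finite over $\mathcal Y$ and has a section over that formal neighbourhood. Its image is a closed analytic subset, and so is all of $\mathcal Y$.
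\end{proof}

\subsection{Rationality at CM points}\label{s3.6}
In this subsection and the next, $B_0$ is a principally polarized abelian variety over $k$ with isocrystal $D$, and $M\subseteq\End^0(B_0)^\times$ is a connected reductive $\Q$-group of similitudes containing the Frobenius torus.

We use the following case of Tate's theorem with additional structures, due to Kisin, Madapusi Pera and Shin \cite[\S2.1]{KMS}. Suppose that a $\overline\Q$-point of a Shimura variety of Hodge type with group $G$ has good reduction, and that a power of the Frobenius of the reduction is central in $G$. Then $\Lie G_\C$, acting on de Rham homology, is spanned by endomorphisms of the reduction.

The next result is closely related to Milne's rationality conjecture.

\begin{prop}
Let $T$ be a maximal torus of $M$. Let $B$ lift $B_0$, up to polarized isogeny, to a finite extension of $W$. Suppose that the Hodge filtration of $B$ is a weight space of a cocharacter $\mu$ of $T_\C$ with weights $0$ and $1$. Then $\Lie M\otimes\C$ is rational for $B$.
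\end{prop}

\begin{proof}
Let $V=H_1(B_\C,\Q)$, with polarization $\psi$. The commutant $R$ of $T$ in $\End^0(B_0)$ preserves the Hodge filtration, so it acts on $B$. Since $T$ contains the Frobenius torus, Tate's theorem gives $R=\End_T(V)$. In particular $B$ has complex multiplication and is defined over $\overline\Q$. As $T(\mathbb{R})$ is compact modulo scalars, $T$ splits over a CM field $L$. Let $L_0$ be the real subfield of $L$.

Put $\mathfrak r=\End(V)\cap(\Lie M\otimes\C)$. This Lie algebra contains $\Lie T$. It also contains each $\Q$-simple factor of $\Lie M$ centralized by $\mu$, because such a factor lifts to $B$. The other factors are generated by root vectors $x_\alpha\in\Lie M\otimes L$ such that $\langle\sigma\alpha,\mu\rangle\neq0$ for some embedding $\sigma\colon L\to\C$. Fix such a root $\alpha$. It suffices to show that $x_\alpha\in\mathfrak r\otimes\C\otimes L$.

We have $x_\alpha^2=0$. So $V_L=V_-\oplus V_0\oplus V_+$, where $\alpha^\vee$ has weights $-1,0,1$. The element $x_\alpha$ kills $V_0\oplus V_+$ and, after extending scalars, maps $V_-$ isomorphically onto $V_+$.

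\emph{Step 1: a rational copy of $\mathfrak{sl}_2$.} The map $\lambda\mapsto\lambda':=\overline{\lambda+\alpha}$ is an involution of the set of $T$-weights of $V_-$, and it preserves multiplicities. Fix a non-zero totally imaginary $\iota\in L$, and consider the hermitian form $\iota\psi(a,\bar b)$ on $V_L$. The weight spaces are orthogonal. Under each $\sigma$, each weight space has pure Hodge type and is therefore definite, with a sign determined by that type. The product of the signs for $\lambda$ and $\lambda'$ depends only on whether $\langle\sigma\alpha,\mu\rangle$ vanishes, and not on $\lambda$.

Choose an orthogonal basis $(v_i)$ of $V_-$ consisting of weight vectors, and an involution $i\mapsto i'$ of the indices covering $\lambda\mapsto\lambda'$. Put $d_i=\iota\psi(v_i,\bar v_i)\in L_0^\times$ and $c=d_1d_{1'}$. Then each $c/(d_id_{i'})$ is totally positive. After enlarging the totally real field $L_0$, it has a square root $s_i=s_{i'}\in L_0$. Define $e\in\End(V_L)$ by
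\[e(v_i)=s_id_i\,\bar v_{i'},\qquad e(V_0\oplus V_+)=0 .\]
Then $e$ has weight $\alpha$. It lies in $\mathfrak{sp}(V_L)$, because $\psi(ev_i,v_j)$ equals $-s_id_id_{i'}/\iota$ for $j=i'$ and is zero otherwise. Moreover $\bar ee=c$ on $V_-$, so $[e,\bar e]=c\,\alpha^\vee$. The span of $e,\bar e,\alpha^\vee$ thus descends to an $L_0$-form $\mathfrak s\subseteq\mathfrak{sp}(V)\otimes L_0$ of $\mathfrak{sl}_2$, normalized by $T$. Enlarging $L_0$ again, we may assume that $\mathfrak s$ splits above $p$.

\emph{Step 2: comparison.} The torus $T$ and the $\Q$-group with Lie algebra $\mathfrak s$ generate a reductive group of similitudes of $V\otimes L_0=H_1(B\otimes L_0,\Q)$. This gives a Shimura datum of Hodge type. The Frobenius torus is central in it, because $\alpha$ is trivial on the centre of $M$. By the theorem quoted above, $\mathfrak s\otimes_\Q\C$ is spanned by its intersection $\mathfrak s'$ with $\End^0(B_0)\otimes L_0$.

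The space $\mathfrak s'$ is stable under $L_0$ and $T$. So $\mathfrak s'\otimes_{L_0}L$ contains a vector $f$ of weight $-\alpha$ which is a multiple of $\bar e$ by a unit of $\C\otimes L$. Now $x_\alpha f\in\End^0(B_0)\otimes L$ has weight zero, so it lies in $R\otimes L\subseteq\End(V)\otimes L$. Hence $x_\alpha fe\in\End(V)\otimes L$.

On the other hand $x_\alpha fe$ is a unit multiple of $x_\alpha\bar ee=cx_\alpha$. It therefore lies in $\mathfrak r\otimes L$, and $x_\alpha\in\mathfrak r\otimes\C\otimes L$.
\end{proof}

\subsection{Period domains}\label{s3.7}
We now remove the CM hypothesis.

\begin{prop}
Let $B$ be a polarized lift of $B_0$ to a finite extension of $W$, whose Hodge filtration $F$ is adapted to $\Lie M$. Then $\Lie M\otimes\C$ is rational for $B$.
\end{prop}

\begin{proof}
Let $\mathcal F$ be the $M_\C$-orbit of $F$. By approximating a regular element of $\Lie M\otimes\Qp$, choose a maximal $\Q$-torus $T\subseteq M$ which is elliptic at $p$. Some cocharacter $\mu$ of $T_\C$ defines a point $F_T\in\mathcal F$. We first show that $F_T$ is weakly admissible.

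Decompose $D=\bigoplus D^c$ according to the Galois orbits $c$, over $\Qp$, of characters of the connected centre of $M$. Each $D^c$ is $M$-stable, and it is isoclinic because the centre contains the Frobenius torus. The decomposition is compatible with every filtration in $\mathcal F$. The Hodge degree of $D^c$ is constant on $\mathcal F$, and it equals the Newton degree because $F$ is admissible.

Let $D'\subseteq D^c$ be a non-zero $T$-stable sub-isocrystal. The mean of its $T$-weights is Galois invariant. Since $T$ is elliptic, this mean is determined by its restriction to the centre, which is the mean of $c$. Pairing with $\mu$, we see that $D'$ and $D^c$ have the same Hodge slope for $F_T$. The Harder--Narasimhan filtration of $(D^c,F_T)$ is $T$-stable, so it is trivial. Thus $F_T$ is weakly admissible. Being defined over a finite extension of $K$, it is admissible.

The tensors fixed by $M$ have slope zero, so $M_K$ is cut out by Frobenius-invariant tensors. These lie in $\mathrm{Fil}^0$ for $F$, and so they define a $\Qp$-group $M'$ acting on the $p$-adic Tate module of $B$. By the crystalline comparison and Steinberg's theorem, that module becomes isomorphic to $D$ over $K$, compatibly with the tensors. This identifies the admissible locus $\mathcal F^{\mathrm{adm}}\subseteq\mathcal F$ with a non-empty $p$-adic period domain for $M'$. Such domains are geometrically connected, by a theorem of Gleason and Louren\c co \cite{GL}.

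Let $\mathcal X$ be the generic fibre, over $\C$, of the Rapoport--Zink space of the polarized group $B_0[p^\infty]$. It maps to $\A^{\mathrm{an}}_\C$ \cite{RZ}. Its period map is an \'etale covering, in the sense of de Jong, of the admissible locus in the Lagrangian Grassmannian \cite{dJ,SW}. Let $\mathcal Y$ be the connected component of the preimage of $\mathcal F$ which contains $B$. It is smooth, and it maps onto the connected space $\mathcal F^{\mathrm{adm}}$.

So $\mathcal Y$ has a point above $F_T$. The constant bundle $\Lie M\otimes\cO$ is rational there, by Proposition \ref{s3.6}. Now apply Lemma \ref{s3.5}.
\end{proof}

\subsection{Rationality at canonical lifts}\label{s3.8}

\begin{thm}
Let $Z$ be linear and let $x$ be a point of its normalization. Then $\fg(Z)_x\otimes\C=\Lie G_\C$ for a reductive $\Q$-group $G\subseteq\GSp(V_x)$. The variety $Z$ is a component of the reduction of the special subvariety defined by $G$.
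\end{thm}

\begin{proof}
Let $X$ be quasi-projective and let $y$ and $M$ be as in Proposition \ref{s3.4}. Lift $x$ to $X$. We shall join the canonical lift of $x$ to a lift of $y$.

Choose an affine open subset of $\A$ which contains the images of $x$ and $y$ and has \'etale coordinates $a_1,\ldots,a_d$. Choose an affine neighbourhood of $x$ and $y$ in $X$ mapping into it. Lift this neighbourhood to a smooth $p$-adic formal scheme $\Spf R$ over $W$, and lift the map to $f\colon\Spf R\to\A$. Put
\[\cO=R[\varpi]\langle s_1,\ldots,s_d\rangle,\qquad\varpi^2=p .\]
There is a unique map $\Spf\cO\to\A$ which agrees with $f$ modulo $\varpi$ and has coordinates $f^*a_i+\varpi s_i$.

Evaluating the convergent isocrystal $\fg(X)$ on $\cO$ gives a horizontal subbundle $\fg\subseteq\End H_1^{\mathrm{dR}}$ on the smooth affinoid $\mathcal X$ with ring $\cO[1/p]$. Fibre functors are locally isomorphic, so the pair $(H_1^{\mathrm{dR}},\fg)$ is locally constant for the flat topology on $\Spec\cO[1/p]$. The locus where the Hodge filtration is adapted is therefore Zariski closed.

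Let $\wh{\Lambda'}$ be the branch of $Z$ at $x$, and let $\wh R$ be the completion of $R$ at $x$. Lift $X^{/x}\to\wh{\Lambda'}$ to a map $\Spf\wh R\to\Lambda'\otimes\wh{\mathbb{G}}_{m,W}$ which sends some $W$-point to the identity. Its coordinates are $f^*a_i+pc_i$ with $c_i\in\wh R$. So it is induced by the homomorphism
\[\cO\to\wh R[\varpi],\qquad s_i\mapsto\varpi c_i .\]
Let $\fp$ be the kernel, and let $\mathcal Y\subseteq\mathcal X$ be its zero locus.

The space $\mathcal Y$ has a point mapping to the canonical lift of $x$. It is geometrically irreducible, since $\wh R[\varpi]$ remains a domain after finite extensions of scalars. The points coming from $\wh R[\varpi]$ are Zariski dense in $\mathcal Y$. Their Hodge filtrations lie in $\exp(\Lambda'\otimes\C)F_x$, and so are adapted by (M4). Hence the Hodge filtration is adapted along all of $\mathcal Y$.

Since $R/p\to\wh R/p$ is injective, we have $\fp\subseteq(\varpi,s_1,\ldots,s_d)$. So $(y,0)$ lies in the special fibre of $\cO/\fp$. This ring is flat over $W$, so some point of $\mathcal Y$ specializes to $(y,0)$. At that point $\fg$ is $\Lie M\otimes\C$, which is rational by Proposition \ref{s3.7}. Lemma \ref{s3.5} now gives the first assertion.

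Let $S$ be the special subvariety defined by $G$. By (M4), $\dim S=\dim\fg(Z)_x^{-1}=\dim Z$. By Lemma \ref{s2.1}, $Z\subseteq\overline S$.
\end{proof}

\section{Proof of the main results}

\subsection{Limits of Hecke translates}\label{s4.1}
Now let $Z\subseteq\Ao$ be any subvariety, let $\cL$ be finite, and fix a sheet $\wt Z\subseteq\A_\cL$. For $\ell\in\cL$, let $H'_\ell$ be the product of those isotropic almost simple factors $H_i$ of $H_\ell(Z)$ for which $H_i^+$ stabilizes $\wt Z$. Write
\[\Lie H_\ell(Z)=\fh'_\ell\oplus\fh''_\ell\]
for the corresponding decomposition into ideals, with $\fh'_\ell=\Lie H'_\ell$. The group $H_\ell'^{\,+}$ is normalized by $\Gamma$ and by $G_\ell(Z)(\Ql)$.

A sequence in $\wt Z$ is \emph{generic} if only finitely many of its terms lie above any given proper closed subset of $Z$. Since $k$ is countable, every dense subset of $Z(k)$ contains the image of a generic sequence.

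\begin{lem}
\begin{enumerate}[{(}a{)}]
\item Let $(z_j)$ be generic, let $g_j\to g$ in $\Sp_{2g}(\mathbb{A}_\cL)$, and suppose that $g_jz_j\in\wt Z$ for all $j$. Then $g$ stabilizes $\wt Z$.
\item If $e\in\Lie H_\ell(Z)$ is nilpotent and $\exp(\Ql e)$ stabilizes $\wt Z$, then $e\in\fh'_\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For each compact open subgroup $U$, the closed set $U\wt Z$ contains $gz_j$ for all large $j$, and hence contains $g\wt Z$. The intersection of the sets $U\wt Z$ is $\wt Z$. So $g\wt Z\subseteq\wt Z$, and equality follows by comparing dimensions.

(b) Suppose that $e$ has a non-zero component in the factor $H_i$, which is then isotropic. The stabilizer of $\wt Z$ in $H_i(\Ql)$ is open by (M1). It is normalized by $\exp(\Ql e)$, so it is unbounded. By Tits' theorem it contains $H_i^+$.
\end{proof}

\subsection{Splitting off the stabilizer}\label{s4.2}
We begin with a remark on the varieties $P$ of \S\ref{s0.2}. By Noot's theorem, each branch of $\overline P$ is the reduction of a subtorus, a translate of which lies in $P$. The maps $P\to S$ and $P\to S_1\times S_2$ are finite, so they are injective on the lattice of this subtorus. Hence
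\begin{equation}\tag{4.2.1}\label{qf}
\overline P\to\overline S\quad\text{and}\quad\overline P\to\overline S_1\times\overline S_2\quad\text{are quasi-finite.}
\end{equation}

\begin{thm}
If $s(Z)>0$, then $Z$ is quasi-weakly special.
\end{thm}

\begin{proof}
Choose $\ell\nmid pN$ at which some maximal Frobenius torus of $Z$ splits, and take $\cL=\{\ell\}$. Then $G_\ell(Z)$ is split. By (M3) and Lemma \ref{s2.2}(c), there is a generic sequence $\tilde z_j\in\wt Z$ above smooth points $z_j\in Z$ with two properties. The torus $T_{z_j}$ is maximal and split at $\ell$, and $Z^{/z_j}$ contains no subtorus of dimension greater than $s(Z)$. Put $\Sigma_j=\Sigma(Z^{/z_j})$.

\emph{Step 1: the tori $\wh{\Sigma_j}$ are algebraic.} The lattice $\Sigma_j$ is stable under an open subgroup of the Galois group, so it is $T_{z_j}$-stable. By Lemma \ref{s3.1}, the Zariski closure $Y_j\subseteq Z$ of $\wh{\Sigma_j}$ is linear. A branch of $Y_j$ containing $\wh{\Sigma_j}$ is a subtorus of $Z^{/z_j}$, and so equals $\wh{\Sigma_j}$.

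We base the monodromy groups of $Y_j$ at this branch. They lie in those of $Z$, and $T_{z_j}$ is a maximal torus in them. By Proposition \ref{s3.2}, $H_\ell(Y_j)^+\tilde z_j\subseteq\wt Z$.

\emph{Step 2: $H_\ell(Y_j)\subseteq H'_\ell$ for some $j$.} Suppose not. The split algebra $\Lie H_\ell(Y_j)$ is spanned by nilpotent elements. So it contains a nilpotent element $e_j'+e_j''$ whose component $e_j''\in\fh_\ell''$ has norm one. For all $c\in\Ql$ we have
\[\exp(ce_j'')\tilde z_j=\exp(-ce'_j)\exp(c(e_j'+e_j''))\tilde z_j\in\wt Z .\]
A subsequence of the $e''_j$ converges to a non-zero nilpotent element $e\in\fh''_\ell$. By Lemma \ref{s4.1}(a), $\exp(\Ql e)$ stabilizes $\wt Z$. This contradicts Lemma \ref{s4.1}(b).

Fix such a $j$, and write $z=z_j$, $Z_1=Y_j$, $\Sigma=\Sigma_j$ and $\Lambda_Z=\Lambda(Z^{/z})$. Let $T_1$ be the identity component of $T_z\cap H_\ell(Z_1)$, which is a $\Q$-torus by \S\ref{s2.4}.

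\emph{Step 3: $T_1$ acts trivially on $(\Lambda_Z/\Sigma)\otimes\Qp$.} The $\{\ell\}$-integral elements of $T_1(\Q)$ which lie in $H_\ell'^{\,+}$ are cocompact in $T_1(\Ql)$. As $T_1$ is split at $\ell$, they are Zariski dense in $T_1$. They fix $\tilde z_j$ and stabilize $\wt Z$, so they preserve $Z^{/z}$. By Theorem \ref{s1.4}, each of them has finite order on $\Lambda_Z/\Sigma$. The subgroup of finite index which acts trivially modulo $p^2$ therefore acts trivially, and it is still dense.

\emph{Step 4: a commuting complement.} By Theorem \ref{s3.8}, $\fg_1:=\fh(Z_1)_z\otimes\C$ is the Lie algebra of a semisimple $\Q$-group $G_1\subseteq\Sp(V_z)$. This group is normalized by $T_z$, and $T_1$ is a maximal torus in it. Write $\fh(Z)_z\otimes\C=\fg_1\oplus\mathfrak q$ as a representation of $G_1T_z$. By (M4),
\[\fg_1^{-1}=\Sigma\otimes\C,\qquad\fg_1^{-1}\oplus\mathfrak q^{-1}=\Lambda_Z\otimes\C .\]
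The weights of $T_1$ on $\fg_1^{-1}$ are roots. So Step 3 shows that $\mathfrak q^{-1}=\Lambda'\otimes\C$, where $\Lambda'$ is the lattice of $T_1$-invariants in $\Lambda_Z$.

The algebra $\fg_1^{-1}$ kills $\mathfrak q^{-1}$ for reasons of degree. The algebra $\fg_1^0$ preserves $\mathfrak q^{-1}$, and it also kills it, because $T_1$ has only the zero weight there. A vector in a finite-dimensional representation which is killed by a parabolic subalgebra is invariant. Hence $\Lambda'$ centralizes $\fg_1$.

Let $G_2$ be the derived group of the connected centralizer of $G_1$ in $\Sp(V_z)$. It is a semisimple $\Q$-group normalized by $T_z$. The elements of $\Lambda'$ are nilpotent, so $\Lambda'\subseteq\Lie G_{2,\C}$.

\emph{Step 5: the product.} Form $P,S_1,S_2$ from $G_1,G_2$ and the canonical lift of $z$. By Theorem \ref{s3.8}, $Z_1$ is a component of $\overline S_1$, and its dimension is $s(Z)>0$.

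Multiplication $\wh\Sigma\times\wh{\Lambda'}\to\wh{\Lambda_Z}$ is an isogeny of formal tori, and $Z^{/z}$ is stable under $\wh\Sigma$. So the reduced preimage of $Z^{/z}$ is $\wh\Sigma\times\cZ_2$ for a formal subvariety $\cZ_2\subseteq\wh{\Lambda'}$. Let $Z_2$ be the Zariski closure of $\cZ_2$, and let $Z^\sharp$ be that of
\[\{(a,b,ab):a\in\wh\Sigma,\ b\in\cZ_2\}.\]
Lemma \ref{s2.1}, in dimension $3g$, gives $Z^\sharp\subseteq\overline P$. By construction $Z^\sharp$ dominates both $Z_1\times Z_2$ and $Z$, and these maps are quasi-finite by \eqref{qf}.
\end{proof}

\subsection{Proof of Theorem A}\label{s4.3}
We show that each of the three conditions is equivalent to $s(Z)>0$.

If (a) holds, then by Noot's theorem $Z^{/z}$ contains a non-trivial subtorus for a dense set of points $z$. So $s(Z)>0$ by Lemma \ref{s2.2}(c). In turn $s(Z)>0$ implies (b), by Theorem \ref{s4.2}.

Suppose that (b) holds. Every branch of a fibre of $Z^\sharp\to Z_2$ has dimension at least $\dim S_1$. It lies in the reduced kernel of the second projection on a branch of $\overline P$. That kernel is a subtorus of dimension $\dim S_1$, so the two coincide. By \eqref{qf}, the closures of the images in $Z$ of the components of these fibres are linear of dimension $\dim S_1$. They are special by Theorem \ref{s3.8}, and their union is dense. This gives (a).

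Finally, (c) implies $s(Z)>0$ by Theorem \ref{s1.4}. Conversely, if $\Sigma(Z^{/z})\neq0$, then the automorphism which is $1+p$ on $\Sigma(Z^{/z})$ and the identity on a complement satisfies (c). \qed

\subsection{Proof of Theorem B}\label{s4.4}
The idea of extracting unipotent groups from Galois orbits inside a Hecke orbit is borrowed from work of Richard and Yafaev in characteristic zero \cite{RY}.

The multipliers of the isogenies fall into finitely many square classes, and there are finitely many level structures. So an $\cL$-Hecke orbit is a finite union of images of orbits of $\Sp_{2g}(\mathbb{A}_\cL)$. Let $Z$ be a component of the closure of $\Xi$ and let $\wt Z\subseteq\A_\cL$ be a sheet. We can find $\tilde x\in\wt Z$ and a generic sequence $z_j=g_j\tilde x\in\wt Z$, all lying above smooth points of $Z$. By Theorem \ref{s3.8} it suffices to prove that $Z$ is linear.

\emph{Step 1: the action of Frobenius.} Let $q$ be a sufficiently divisible even power of $p$, so that $Z$ and the image $x$ of $\tilde x$ are defined over $\mathbb{F}_q$. Let $\phi$ be the endomorphism of $\A_\cL$ which twists by the $q$-th power Frobenius and divides the level structure by $\sqrt q$. It commutes with $\Sp_{2g}(\mathbb{A}_\cL)$.

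We have $\phi\tilde x=\gamma\tilde x$, where $\gamma$ is the image of $(\pi/\sqrt q)^{\pm1}$. We may assume that $\gamma$ is close to $1$ at every $\ell\in\cL$. The sheets $\phi\wt Z$ and $\gamma\wt Z$ both contain $\gamma\tilde x$, so they are equal. Hence $\gamma^{-n}g_j\gamma^n\tilde x=\gamma^{-n}\phi^nz_j\in\wt Z$ for all $n\geq0$.

Fix $\ell\in\cL$, and put $\xi=\log\gamma_\ell$ and $\xi_j=g_j\xi g_j^{-1}$. The closure of the set of powers of $\gamma$ contains $\exp(\mathbb{Z}_\ell\xi)$. Therefore
\begin{equation}\tag{4.4.1}\label{fr}
\exp(-c\xi)\exp(c\xi_j)\,z_j\in\wt Z\qquad\text{for all }c\in\mathbb{Z}_\ell .
\end{equation}
The element $\xi_j$ lies in the Lie algebra of the Frobenius torus at $z_j$, hence in $\Lie G_\ell(Z)$. Write $\xi_j=\zeta_j+\xi'_j+\xi''_j$, with $\zeta_j$ central, $\xi'_j\in\fh'_\ell$ and $\xi''_j\in\fh''_\ell$. The $\xi_j$ are semisimple with fixed eigenvalues, so they fall into finitely many $H_\ell(Z)(\Ql)$-orbits. We pass to a subsequence lying in one orbit; then $\zeta_j=\zeta$ is constant.

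\emph{Step 2: the $\xi''_j$ are bounded.} Suppose not. Along a subsequence there are scalars $c_j\to0$ such that $c_j\xi''_j$ tends to a non-zero element $e\in\fh_\ell''$. The eigenvalues tend to zero, so $e$ is nilpotent.

Fix $c\in\Ql$. For large $j$ the element $\exp(cc_j\xi'_j)$ is conjugate to an element close to $1$, and so lies in $H_\ell'^{\,+}$. This group is normalized by $G_\ell(Z)(\Ql)$ and stabilizes $\wt Z$. We may therefore remove this factor from \eqref{fr}, and obtain
\[\exp(-cc_j\xi)\exp(cc_j\zeta)\exp(cc_j\xi''_j)\,z_j\in\wt Z .\]
The product of the three exponentials tends to $\exp(ce)$. This contradicts Lemma \ref{s4.1}.

\emph{Step 3: a dense orbit.} Put $H'^{+}=\prod_{\ell\in\cL}H_\ell'^{\,+}$. For each $\ell$ the $\xi_j'$ lie in finitely many $H_\ell'^{\,+}$-orbits. By Step 2 we can thus choose $b_j\in H'^{+}$ such that $b_j\xi_jb_j^{-1}$ is bounded, for every $\ell\in\cL$. Semisimple conjugacy classes are closed, so the $b_jg_j$ are bounded modulo the centralizer of $\gamma$.

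By Tate's theorem, this centralizer is the group of $\mathbb{A}_\cL$-points of the unitary group of $\End^0(A_x)$. The stabilizer of $\tilde x$ is cocompact in it. So the points $b_jz_j$ lie above finitely many points of $Z$, and hence in finitely many $\Gamma$-orbits. Since $\Gamma$ normalizes $H'^{+}$, the $H'^{+}$-orbit of one of the $z_j$ has dense image in $Z$. Call this point $z$.

\emph{Step 4: linearity.} Lift $z$ to a point $\hat z$ of the tower for all primes other than $p$, and let $\wh Z$ be the sheet through $\hat z$. The sheets above $\wt Z$ form a homogeneous space under the profinite covering group, and the action of $H'^{+}$ commutes with that group. So $H'^{+}$ acts on them through a homomorphism to a profinite group. It is generated by divisible subgroups, so this homomorphism is trivial.

Thus $\wh Z$ contains $H'^{+}\hat z$, and by Step 3 it is the closure of this orbit. The elements of $T^1_z(\Q)$ which are integral at $p$ fix $\hat z$ and normalize $H'^{+}$. They therefore stabilize $\wh Z$, and $Z$ is linear by Lemma \ref{s3.1}. \qed

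\section{Remarks on the hypotheses}

\subsection{}
One cannot replace ``quasi-weakly special'' by ``special'' in Theorem A. In Chai's example, recorded in \cite{J1}, $Z$ is the product of a modular curve with a non-special curve in a product of two modular curves.

Ordinariness enters through the Serre--Tate torus. Outside the ordinary locus the statements themselves would have to allow central leaves, since prime-to-$p$ Hecke orbits are dense in these \cite{DvH}.

Finally, the characteristic $p$ Mumford--Tate conjecture of \cite{J1} predicts that $\fg(Z)_x$ is rational for every $Z\subseteq\Ao$. Our argument does not reach this. The point $y$ of \S\ref{s3.4} is produced by Hecke symmetry, and a general subvariety has none.

\end{document}
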